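\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\tn}[1]{[\![#1]\!]}

\begin{document}
\title{Mach and inviscid limits with the no-slip condition on exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

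\begin{abstract}
We study the simultaneous low Mach number and inviscid limit for a viscous gas with transported entropy which adheres to an analytic obstacle in $\RR^3$. The gas is at rest in the distant past and is set in motion by the obstacle or by an analytic force. The start may be impulsive, in which case the flow carries sound waves of order one. We first bound the solutions in a conormal analytic norm, on a time interval independent of both the Mach number and the viscosity. We then show that they converge to a solution of the stratified incompressible Euler equations when the two parameters tend to zero in an arbitrary way. No condition of Kato type is assumed. As an application, we derive d'Alembert's paradox for a short time from the compressible Navier--Stokes equations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The flow of a gas past a body is commonly described by the incompressible Euler equations when the Mach number $\eps$ and the viscosity $\nu$ are small. Justifying this description requires two singular limits. The study of the limit $\eps\to0$ goes back to \cite{E,KM}. For non-isentropic inviscid flows with sound waves of order one, called ill-prepared, it was carried out by M\'etivier and Schochet \cite{MS} in the whole space and by Alazard \cite{A1} in exterior domains. Jang, Kukavica, and Li \cite{JKL1,JKL2} obtained the corresponding results in analytic norms. For the joint limit $\eps,\nu\to0$, see \cite{M,A2,FN} when there is no boundary, and Sun \cite{Su} for uniform estimates under the Navier slip condition.

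The no-slip condition creates two boundary layers of order one: the Prandtl layer, of width $\sqrt\nu$, and an oscillating layer of width $\sqrt{\eps\nu}$ driven by the sound. For fixed $\nu$, the Mach limit is treated in \cite{DGLM} for weak solutions and in \cite{GJJO} for well-prepared strong solutions. The inviscid limit of incompressible flows holds under analyticity assumptions; see Sammartino and Caflisch \cite{SC}, and also \cite{KVW,BNNT}. Wang, Wang, and Zhang \cite{WWZ} proved it for isentropic compressible flows in the half-plane at a fixed Mach number. The closest results on the joint limit are those of Masmoudi, Sun, Wang, and Zhang \cite{MSWZ}, where only the vertical viscosity vanishes, and of Bhandari, Ne\v casov\'a, and Roy \cite{BNR}, where convergence is conditional on a boundary layer criterion in the spirit of \cite{K2,Sue}. To our knowledge, no unconditional result is available when the full viscosity vanishes, even for a flat wall.

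Our aim is to prove such a result for the system of \cite{JKL2} with the viscous stress added. Theorem~\ref{T1} gives analytic bounds which are uniform in $(\eps,\nu)\in(0,1]^2$, and Theorem~\ref{T2} gives the convergence to the stratified incompressible Euler equations. The obstacle is an arbitrary analytic body in $\RR^3$, and it may trap sound. The entropy variations and the sound waves may be large, and there is no relation between $\eps$ and $\nu$.

Our norms contain all powers of $\eps\partial_t$. For the Cauchy problem this would require infinitely many compatibility conditions, which are hard to meet for analytic data; cf.~\cite{JKL2,WWZ}. We therefore let the gas start from rest at $t=-\infty$, and no compatibility condition is then needed. This covers the classical problem of a body accelerated from rest. By means of an impulse of duration $\eps$, it also produces the Euler flow with any analytic initial data (Corollary~\ref{C1}). We make no claim about the viscous Cauchy problem with prescribed data at $t=0$, and our model has neither heat conduction nor viscous heating.

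The main difficulty is to bound conormal derivatives. They do not commute with the singular acoustic operator near a curved wall, so only the pure time derivatives have a uniform energy estimate. In \cite{JKL2}, spatial derivatives are reduced to time derivatives and the vorticity, but here the vorticity is unbounded. We replace this scheme by a linear estimate, Lemma~\ref{L0}, which reduces conormal derivatives to time derivatives without any loss and without a boundary layer expansion. The pressure is controlled by a relaxation inequality, and the solenoidal velocity by duality with the Stokes problem. To bound the velocity pointwise, we integrate the momentum equation in time and use a Morrey norm over parabolic cylinders at the wall, which treats both layers at once. The pointwise bound loses finitely many derivatives. This loss is recovered because the bound is needed only in a thin strip.

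The paper is organized as follows. Section~\ref{sec2} describes the problem. In Section~\ref{sec3}, we introduce the vector fields and state the results and the main lemma. Section~\ref{sec4} contains the commutator and product rules. Lemma~\ref{L0} is proven in Sections~\ref{sec5} and~\ref{sec6}, and the two theorems in Sections~\ref{sec7} and~\ref{sec8}. We borrow from \cite{JKL2} the use of global analytic vector fields, which originates in \cite{Ko}, and of a small parameter balancing the radii. Conormal spaces containing $\eps\partial_t$ are used in \cite{MRS,Su}. Conormal analytic classes for the Euler equations are studied in \cite{IKS}, with a view to the inviscid limit. The exchange of the normal derivative of the normal velocity for a time derivative appears in \cite{WWZ}.

\section{The setting and notation}\label{sec2}

Let $\Omega\subseteq\RR^3$ be a connected exterior domain with a nonempty compact analytic boundary and outward unit normal $\mathbf n$. The obstacle translates with a velocity $V(t)$. In coordinates attached to it, the density $\rho$, the absolute velocity $v$, the pressure $P$, and the entropy $S$ satisfy
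\begin{align*}
&(\partial_t+\cT)\rho+\rho\dive v=0,\qquad
\rho(\partial_t+\cT)v+\eps^{-2}\nabla P=\nu\cA v+f,\qquad
(\partial_t+\cT)S=0,
\end{align*}
where
\[
\cT=(v-V)\cdot\nabla,\qquad \cA v=\Delta v+\lambda\nabla\dive v,
\]
and $\lambda\ge0$ is fixed. Given an equation of state $\rho=R(S,P)$, we write $P=\bar P+\eps p$, $r(S,y)=R(S,\bar P+y)$, and $a=\partial_yr/r$. With $u=(p,v)$, the system becomes
\begin{align}
&E(S,\eps p)(\partial_t+\cT)u+\eps^{-1}Lu-\nu\cA u=F,\qquad (\partial_t+\cT)S=0,\label{NS}\\
&v|_{\partial\Omega}=V,\qquad (u,S)\to(0,S_0)\quad\text{as }t\to-\infty,\label{BC}
\end{align}
where
\[
E=\begin{pmatrix}a&0\\0&rI_3\end{pmatrix},\qquad
L=\begin{pmatrix}0&\dive\\ \nabla&0\end{pmatrix},\qquad \cA u=(0,\cA v).
\]
Here $F=(f_0,f)$, so a mass source $f_0$ is also allowed. We assume only that $a$ and $r$ are positive and real-analytic near $\RR\times\{0\}$, which is true for an ideal gas. We write $E_0$, $a_0$, $r_0$ for the values at $(S_0(x),0)$, and we set $\mu=\eps\nu$.

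We denote by $d$ the distance to $\partial\Omega$, and we put $\Omega_\delta=\{x\in\Omega:d<\delta\}$. We fix $\delta_0\in(0,1]$ such that the normal coordinates are smooth on $\Omega_{2\delta_0}$. The space of divergence-free $L^2$ fields with zero normal trace is $L^2_\sigma$. The orthogonal projection onto it is $\PP$, and $\QQ=1-\PP$. A function $c$ is \emph{uniformly analytic} if $|\partial^\alpha c|\le C^{|\alpha|+1}|\alpha|!$ on $\bar\Omega$. A \emph{combination} always means a linear combination with uniformly analytic coefficients.

\section{Conormal vector fields in an exterior domain and the main results}\label{sec3}

\subsection{Conormal vector fields}
Let $\psi$ solve $\Delta\psi=\psi-1$ in $\Omega$, with $\psi|_{\partial\Omega}=0$ and $1-\psi\in H^1(\Omega)$. By the maximum principle and the Hopf lemma, $\psi$ is comparable to $\min\{d,1\}$, and $\nabla\psi\ne0$ on $\partial\Omega$. Analytic elliptic regularity (cf.~\cite[Lemma~3.2]{JKL2}) gives
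\[
|\partial^\alpha(1-\psi)|\le C^{|\alpha|+1}|\alpha|!\,e^{-|x|}.
\]
Let $T_1,\dots,T_{18}$ be the vector fields
\[
\nabla(\psi\cos x_i)\times e_k,\qquad \nabla(\psi\sin x_i)\times e_k,\qquad 1\le i,k\le3,
\]
which we identify with first order operators. For a vector field $w$, denote $\sigma[w]=\psi^{-1}w\cdot\nabla\psi$.

\begin{Lemma}\label{Lvf}
The fields $T_j$ are divergence-free and tangential to $\partial\Omega$, and $T_j$ and $\sigma[T_j]$ are uniformly analytic. The fields $\nabla\psi\times e_k$ and $\psi e_k$ are combinations of the $T_j$. Every $w$ is a combination of $w\cdot\nabla\psi$ and the $w\cdot T_j$, and
\begin{equation}\label{transport}
w\cdot\nabla=\sum_{j}c_j[w]\,T_j,
\end{equation}
where $c_j[w]$ is a combination of $\sigma[w]$ and the components of $w$.
\end{Lemma}

\begin{proof}
The first statement is immediate. The second follows from
\[
\nabla\psi=\cos x_i\nabla(\psi\cos x_i)+\sin x_i\nabla(\psi\sin x_i),\qquad
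\psi e_i=\cos x_i\nabla(\psi\sin x_i)-\sin x_i\nabla(\psi\cos x_i).
\]
For the rest, use $(|\nabla\psi|^2+\psi)w=(w\cdot\nabla\psi)\nabla\psi+\nabla\psi\times(w\times\nabla\psi)+\psi w$ and the fact that $|\nabla\psi|^2+\psi$ is bounded from below.
\end{proof}

We set $T_0=\eps\partial_t$, and $T^I=T_{i_1}\cdots T_{i_n}$ for a word $I=(i_1,\dots,i_n)$ of length $|I|=n$. A word is \emph{mixed} if it has a nonzero letter, and \emph{spatial} if all of its letters are nonzero. We lift the boundary condition by
\[
BV=\tfrac12\curl\bigl((1-\psi^2)V\times x\bigr).
\]
This field is divergence-free and decays exponentially, and $BV-V$ equals $\psi$ times a combination of the components of $V$. We write
\[
b=(0,BV),\qquad U=u-b=(p,w),
\]
so that $w|_{\partial\Omega}=0$ and $Lu=LU$.

\subsection{Main results}
Fix $M_0>0$ and $\tau_0\in(0,1]$, and assume that
\begin{equation}\label{S0}
\|\partial^\alpha S_0\|_{L^2}\le M_0\tau_0^{-|\alpha|}|\alpha|!,\qquad \alpha\in\mathbb N_0^3.
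\end{equation}
The data $V$ and $F$ are smooth for $t\le t_0$, with $V(-\infty)=0$. We assume that there is a function $\phi$ such that, for all $i$, $\alpha$, and $t\le t_0$,
\begin{equation}\label{data}
\|\partial^\alpha T_0^iF(t)\|_{L^2}+|T_0^i\dot V(t)|\le\phi(t)\,\tau_0^{-i-|\alpha|}\,i!\,|\alpha|!,\qquad
\int_{-\infty}^t\phi\,ds\le m(t):=Me^{K(t-t_0)}.
\end{equation}
Only the integral of $\phi$ is restricted, so $F$ and $\dot V$ may be of size $1/\eps$. The first theorem provides the uniform bounds.

\begin{Theorem}\label{T1}
There exist $c_0,\tau_1,C>0$, depending only on $\Omega$, $a$, $r$, $\lambda$, $M_0$, and $\tau_0$, with the following property. Let $\eps,\nu\in(0,1]$, and assume \eqref{S0}--\eqref{data} with $K\ge2$ and
\begin{equation}\label{small}
0<M\le c_0\min\{K,1/\eps\}.
\end{equation}
Then \eqref{NS}--\eqref{BC} has a solution on $(-\infty,t_0]$, smooth for $x\in\Omega$, such that $v-BV\in C((-\infty,t_0];H^1_0)$ and
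\begin{equation}\label{bound}
\|T^I(p,v,S-S_0)(t)\|_{L^2\cap L^\infty}+\|T^I\sigma[v-V](t)\|_{L^\infty}\le Cm(t)\,\tau_1^{-|I|}|I|!
\end{equation}
for all words $I$ and $t\le t_0$. The solution is unique among those satisfying a bound of this form.
\end{Theorem}

In \eqref{small}, $M$ is the scale of the velocity, so $M/K$ measures the distance traveled and $\eps M$ the actual Mach number. The velocity itself need not be small.

The second theorem concerns the limit system
\begin{equation}\label{Euler}
\begin{aligned}
&\partial_t\bigl(r(S,0)v-\cF\bigr)+\cT\bigl(r(S,0)v\bigr)+\nabla\pi=0,\qquad (\partial_t+\cT)S=0,\\
&\dive v=0,\qquad (v-V)\cdot\mathbf n|_{\partial\Omega}=0,
\end{aligned}
\end{equation}
where $\cF$ is the time primitive of the force. By a \emph{conormally analytic solution} we mean a pair $(v,S)$ which satisfies \eqref{bound} for spatial words, with some $C,\tau_1>0$, and such that for almost every $t$ we have $v-BV\in L^2_\sigma$ and
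\begin{equation}\label{Eint}
\PP\bigl(r(S,0)v-\cF\bigr)(t)=-\int_{-\infty}^t\PP\cT\bigl(r(S,0)v\bigr)\,ds,\qquad S(t)=S_0-\int_{-\infty}^t\cT S\,ds.
\end{equation}

\begin{Theorem}\label{T2}
Assume \eqref{S0} and $|S_0(x)|\le C(1+|x|)^{-1-\zeta}$ for some $\zeta>0$. Let $(\eps_k,\nu_k)\to(0,0)$, and let $V_k$ and $F_k=(f_{0,k},f_k)$ satisfy the assumptions of Theorem~\ref{T1} with the same $M$, $K$, and $t_0$. Suppose that, for almost every $t$, we have $V_k(t)\to V(t)$ and $\int_{-\infty}^tf_k\,ds\to\cF(t)$ weakly in $L^2$. Then \eqref{Euler} has a unique conormally analytic solution $(v,S)$, and
\[
\sum_{I\text{ spatial}}\frac{\delta^{|I|}}{|I|!}\,\bigl\|T^I(p_k,\,v_k-v,\,S_k-S)\bigr\|_{L^q((-\infty,t_0)\times(\Omega\cap B_R))}\to0
\]
for all $\delta\in(0,\tau_1/18)$, $q\in[1,\infty)$, and $R>0$.
\end{Theorem}

The limit in general slips along the wall, so $q=\infty$ is not admissible. We give two applications. Let $\chi(s)=\frac12\cosh^{-2}s$.

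\begin{Corollary}[Impulsive start]\label{C1}
Let $S_0$ be as in Theorem~\ref{T2}, let $u_0=(p_0,v_0)$ satisfy the bounds \eqref{S0}, and let $V_0\in\RR^3$. Set
\[
V=\tfrac12\bigl(1+\tanh(t/\eps)\bigr)V_0,\qquad F=\eps^{-1}\chi(t/\eps)E_0u_0.
\]
There exist $t_0,\eps_0>0$ such that the solutions exist up to the time $t_0$ for all $\eps\le\eps_0$ and $\nu\le1$, and they converge as in Theorem~\ref{T2} when $(\eps,\nu)\to0$. The limit is at rest for $t<0$. For $t>0$, it solves the unforced system \eqref{Euler} with $V=V_0$ and the initial data $(w_0,S_0)$, where $w_0-BV_0\in L^2_\sigma$ and $\PP(r_0w_0)=\PP(r_0v_0)$.
\end{Corollary}

No boundary or divergence condition is imposed on $u_0$. For $V_0=0$, we recover the limit problem of \cite{A1,JKL2}. For $u_0=0$, no force acts on the gas at any time.

For the second application, let $\Phi_i$ be the decaying harmonic function in $\Omega$ with $\partial_{\mathbf n}\Phi_i=\mathbf n_i$, and let $\mathbb M_{ij}=\int_\Omega\nabla\Phi_i\cdot\nabla\Phi_j$ be the added mass matrix.

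\begin{Corollary}[d'Alembert's paradox]\label{C2}
In Theorem~\ref{T2}, assume that $S_0=0$, $F_k=0$, $a=\partial_yr/r$, and $r(0,0)=1$. Then $v=\sum_iV_i\nabla\Phi_i$, and the force exerted by the gas on the obstacle converges to $-\mathbb M\dot V$ in the sense of distributions on $(-\infty,t_0)$. In particular, for the impulsive start, the drag and the lift tend to zero in $\mathcal D'(0,t_0)$.
\end{Corollary}

\subsection{The main lemma}
Let $Z_0=T_0$ and $Z_j=\kappa T_j$ for $j\ge1$, where $\kappa\in(0,1]$ is a small constant. For a function $g$ on $(-\infty,t]\times\Omega$, we define
\begin{align*}
\|g\|_1&=\|e^{t-s}g(s,x)\|_{L^2_{s,x}},&
\|g\|_2&=\|g\|_{L^\infty_sL^2_x},\\
\|g\|_3&=\sup_{s\le t,\ \delta\le\delta_0}(\nu\delta^{-3})^{1/2}\|g\|_{L^2(\cC_\delta(s))},&
\|g\|_4&=\|g\|_{L^\infty_{s,x}},
\end{align*}
where $\cC_\delta(s)=(s-\delta^2/\nu,s)\times\Omega_\delta$. The first two are also used for functions of time only. Note that $\|g\|_3\le C\|g\|_4$ and $\|g\|_{L^1_sL^2_x}\le\|g\|_1$. Let $\tau=\tau_0/6$, $z\in[\tau,3\tau]$, and let $N\ge51+1/\eps$ be an integer or $\infty$. We put
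\[
|g|_{l,n}=\max_{|I|\le n}\frac{\|Z^Ig\|_l}{|I|!},\qquad
\|g\|_{l,q}=\sum_{n=0}^{N+q}(1+n)^qz^n|g|_{l,n},\qquad
\|g\|_{A^k}=\sum_{l=1}^4\|g\|_{l,q_l+k},
\]
where $(q_1,q_2,q_3,q_4)=(50,11,6,2)$, and we abbreviate $A=A^0$. The dependence on $t$, $z$, and $N$ is not displayed. The pure time derivatives are measured by
\[
\cE_{l,n}=\max_{i\le n}\frac{\|Z_0^iU\|_l}{i!},\qquad \cE=\sum_{l=1}^2\sum_{n=0}^{N+q_l}(1+n)^{q_l}z^n\cE_{l,n}.
\]

From now on, $C$ denotes constants depending only on the quantities listed in Theorem~\ref{T1}. In particular, they do not depend on $\kappa$. The constants implied by $\les$ may also depend on $\kappa$. Neither kind depends on $\eps$, $\nu$, $K$, $M$, $t$, $z$, $N$, or the order of differentiation.

\begin{Lemma}\label{L0}
Let $\kappa$ be sufficiently small and $N<\infty$. Suppose that $U=(p,w)$ and $H=(h_0,h)$ satisfy
\begin{equation}\label{lin}
E_0\partial_tU+\eps^{-1}LU-\nu\cA U=\partial_tH.
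\end{equation}
Assume that, for every $I$, the functions $Z^IU$ and $Z^IH$ are $O(e^{Kt})$ in $L^2\cap L^\infty$, and $Z^Iw$ is $O(e^{Kt})$ in $H^1_0$. Then
\[
\|U\|_A+\|\sigma[w]\|_{A^{-1}}\les\cE+\|H\|_A.
\]
\end{Lemma}

\section{Commutator and product estimates}\label{sec4}

The first lemma is a version of the commutator estimates in \cite{Ko,JKL2}. We write $J\subsetneq I$ if $J$ is obtained by deleting a nonempty set of positions from $I$, and $I\setminus J$ for the deleted word.

\begin{Lemma}\label{Lcomm}
Let $\Lambda_0=\Lambda_0'=Z_0$, and for $j\ge1$ let $\Lambda_j-Z_j$ and $\Lambda'_j-Z_j$ be $\kappa$ times uniformly analytic matrices. Let $\cB$ be a spatial operator of order at most two with uniformly analytic coefficients. Then
\[
\Lambda'^I\cB=\cB\Lambda^I+\sum_{J\subsetneq I}\cB_{I\setminus J}\Lambda^J.
\]
Here $\cB_{I'}$ has order at most that of $\cB$, and it vanishes unless $I'$ is spatial. The $C^2$ norm $\beta_{I'}$ of its coefficients satisfies $\beta_{I'}\le C(C\kappa)^{|I'|}|I'|!$. For small $\kappa$, we thus have
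\begin{equation}\label{sumbeta}
\frac1{|I|!}\sum_{J\subsetneq I}\beta_{I\setminus J}\,|J|!\le C\kappa.
\end{equation}
\end{Lemma}

\begin{proof}
The formula follows by induction, with $\cB_{I'}$ obtained by iterating the maps $\cB\mapsto\Lambda_j'\cB-\cB\Lambda_j$. For $j=0$ the map is zero. For $j\ge1$ it does not raise the order, and it acts on the coefficients as $\kappa$ times a first order operator with uniformly analytic coefficients. By the Cauchy estimate, such an operator has norm $C/(\rho-\rho')$ between the analytic norms with small radii $\rho>\rho'$. Taking $k$ equal steps gives $(Ck)^k\le C^kk!$. Finally, there are $\binom{|I|}{k}$ ways to delete $k$ positions, so the left side of \eqref{sumbeta} is at most $\sum_{k\ge1}C(C\kappa)^k$.
\end{proof}

The same Cauchy estimate in $L^2$, together with the Sobolev inequality and \eqref{data}, gives
\begin{equation}\label{src}
\|Z^I(F,\partial_tb)\|_{L^2\cap L^\infty}\le C\phi\,\tau_0^{-|I|}|I|!,\qquad
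\|Z^I(b,\cA b,V\cdot\nabla S_0)\|_{L^2\cap L^\infty}\le Cm\,\tau_0^{-|I|}|I|!
\end{equation}
for small $\kappa$.

We use the Lie derivatives
\[
\cL_jw=Z_j\cdot\nabla w-w\cdot\nabla Z_j,\qquad (\tilde\cL_jw)_i=Z_j\cdot\nabla w_i+\partial_iZ_j\cdot w,
\]
with $\cL_0=\tilde\cL_0=Z_0$. Since $\dive Z_j=0$, for $j\ge1$ we have
\begin{equation}\label{Lie}
\cL_jw=\curl(w\times Z_j)+Z_j\dive w,\qquad \dive\cL_jw=Z_j\dive w,\qquad \tilde\cL_j\nabla g=\nabla Z_jg.
\end{equation}
We write $g_I=Z^Ig/|I|!$ for scalars and $w_I=\cL^Iw/|I|!$ for vector fields. For $|I|\le n$ and a uniformly analytic $c$, Lemma~\ref{Lcomm} gives
\begin{equation}\label{equiv}
\Bigl\|\frac{Z^Iw}{|I|!}-w_I\Bigr\|_l+\Bigl\|\frac{\tilde\cL^I(cw)}{|I|!}-cw_I\Bigr\|_l\le C\kappa|w|_{l,n},\qquad
\|(cg)_I-cg_I\|_l\le C\kappa|g|_{l,n}.
\end{equation}
In particular, $|cg|_{l,n}\le C|g|_{l,n}$ and $\|\nabla g_I\|_l\le C|\nabla g|_{l,n}$. Also, $|Z_jg|_{l,n}\le(n+1)|g|_{l,n+1}$, and hence $\|T_jg\|_{l,q}\les\|g\|_{l,q+1}$.

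\begin{Lemma}\label{Lprod}
For $0\le q\le51$, we have
\begin{equation}\label{prod}
\|fg\|_{l,q}\les\|f\|_{l,q}\|g\|_{4,0}+\|f\|_{4,0}\|g\|_{l,q}.
\end{equation}
If $\Psi$ is analytic near $\RR\times\{0\}$ and $\|(\Sigma,y)\|_{4,0}$ is sufficiently small, then
\begin{equation}\label{comp}
\|\Psi(S_0+\Sigma,y)-\Psi(S_0,0)\|_{l,q}\les\|(\Sigma,y)\|_{l,q}.
\end{equation}
Moreover, the norm $\|\cdot\|_l$ of the time primitive of $g$, with the final time $t$, is at most the integral over $s\le t$ of $\|g\|_l$ with the final time $s$. The same holds for $\|\cdot\|_{l,q}$.
\end{Lemma}

\begin{proof}
The Leibniz rule gives $|fg|_{l,n}\le\sum_{i\le n/2}\bigl(|f|_{l,n-i}|g|_{4,i}+|f|_{4,i}|g|_{l,n-i}\bigr)$. Since $n\le N+q$ implies $n/2\le N$, we get \eqref{prod}, and also $\|fg\|_{4,0}\le\|f\|_{4,0}\|g\|_{4,0}$. For \eqref{comp}, expand $\Psi$ in powers $\Sigma^iy^j$. The coefficients are uniformly analytic, with a common radius and the size $C^{i+j+1}$, and \eqref{prod} applies term by term. The last statement is Minkowski's inequality for $\int_0^\infty g(\cdot-s)\,ds$.
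\end{proof}

\begin{Lemma}\label{Lhardy}
We have
\begin{align}
\|g\|_{4,q}&\les\|g\|_{2,q+2}+\|\nabla g\|_{2,q+2},\label{sob}\\
\|\nabla(w\cdot\nabla\psi)\|_{l,q}&\les\|w\|_{l,q+1}+\|\dive w\|_{l,q}.\label{normal}
\end{align}
If $Z^Iw\in H^1_0$ for all $I$, then $\|\sigma[w]\|_{l,q}$ is also bounded by the right side of \eqref{normal}.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Lvf}, the $T_j$ generate all smooth tangential fields. The Sobolev inequality in the normal coordinates therefore gives $\|g\|_{L^\infty}\le C\sum\|T^Jg\|_{H^1}$, with the sum over spatial words of length at most two, and \eqref{sob} follows. The inequality \eqref{normal} follows from Lemma~\ref{Lvf} and
\begin{equation}\label{nid}
\partial_i(w\cdot\nabla\psi)=\partial_i\psi\dive w+\sum_k(\partial_k\psi\,\partial_i-\partial_i\psi\,\partial_k)w_k+w\cdot\nabla\partial_i\psi.
\end{equation}
Finally, $Z^I(g/\psi)=\psi^{-1}\Lambda^Ig$ with $\Lambda_j=Z_j-\kappa\sigma[T_j]$. For $g$ vanishing on $\partial\Omega$, Hardy's inequality along the normals gives $\|g/\psi\|_l\le C(\|g\|_l+\|\nabla g\|_l)$ for each $l$. We apply it to $\Lambda^I(w\cdot\nabla\psi)$ and use Lemma~\ref{Lcomm}.
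\end{proof}

\section{Derivative reductions for the pressure and the velocity}\label{sec5}

In this section and the next, $U$ and $H$ are as in Lemma~\ref{L0}. Norms without a subscript are $L^2(\Omega)$ norms at a fixed time. With $\varrho=a_0p-h_0$, the system \eqref{lin} reads
\begin{equation}\label{lin2}
\dive w=-Z_0\varrho,\qquad \nabla p-\cA(\mu w)=Z_0(h-r_0w).
\end{equation}

\subsection{The Stokes inequality}
For $\pi\in L^2$ and $W\in H^1_0$, we have
\begin{equation}\label{necas}
\|\pi\|\le C\bigl(\|\nabla\pi\|_{H^{-1}}+\|\pi\|_{H^{-1}}\bigr),\qquad
|\langle\pi,\dive W\rangle|\le C\|\nabla\pi\|_{H^{-1}}\bigl(\|W\|+\|\dive W\|\bigr).
\end{equation}
Indeed, cover $\Omega$ by uniformly Lipschitz domains $O_i$ of unit size with a bounded overlap and a partition of unity $\chi_i$. Let $\pi_i$ be the average of $\pi$ against a smooth bump in $O_i$. The Ne\v cas inequality \cite{G} states that $\|\pi-\pi_i\|_{L^2(O_i)}\le C\|\nabla\pi\|_{H^{-1}(O_i)}$. Hence $\pi'=\sum\chi_i\pi_i$ satisfies $\|\pi-\pi'\|+\|\nabla\pi'\|\le C\|\nabla\pi\|_{H^{-1}}$ and $\|\pi'\|\le C\|\pi\|_{H^{-1}}$, which gives \eqref{necas}.

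\begin{Lemma}\label{Lstokes}
Let $l\in\{1,2\}$ and $n\ge1$. Suppose that $\nabla\pi-\cA W=g$, where all $Z^I(\pi,g)$ are $O(e^{Kt})$ in $L^2$ and all $Z^IW$ are $O(e^{Kt})$ in $H^1_0$. Set
\[
\Gamma=\max_{|J|<n}\frac{\|Z^Jg\|_l}{(|J|+1)!}+|W|_{l,n}+\min\{|\pi|_{l,n},|\dive W|_{l,n}\}.
\]
Then
\begin{equation}\label{pure}
\|\nabla Z_0^iW\|_l\le C(i+1)!\,\Gamma,\qquad i<n.
\end{equation}
For every mixed $I$ with $|I|\le n$, there is a function $e$ of time with $\|e\|_l\le C\sqrt\kappa\,\Gamma$ such that
\begin{equation}\label{stokes}
\|\pi_I\|^2+\|\nabla W_I\|^2\le C_1\langle\pi_I,\dive W_I\rangle+e^2
\end{equation}
at every time, where $C_1>0$ is a constant. In particular, $\|\pi_I\|_l+\|\nabla W_I\|_l\le C\Gamma$.
\end{Lemma}

\begin{proof}
Testing the equation with $W$ gives $\|\nabla W\|^2\le\langle\pi,\dive W\rangle+\|g\|\|W\|$. We bound the pairing either by $C\|\pi\|\|\nabla W\|$ or by \eqref{necas}, and get
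\[
\|\nabla W\|\le C\bigl(\|g\|+\|W\|+\min\{\|\pi\|,\|\dive W\|\}\bigr).
\]
Applied to $Z_0^i(\pi,W,g)$, this is \eqref{pure}.

Let $\Xi$ be the maximum of $\|\nabla W_J\|_l$ over mixed words with $|J|\le n$. Since $Z_0$ commutes with the other operators, we may write $I=(j,I')$ with $j\ge1$. Applying $\tilde\cL^I/|I|!$, we obtain
\[
\nabla\pi_I-\cA W_I=g',\qquad g'=\frac1{|I|!}\Bigl(\tilde\cL_j\tilde\cL^{I'}g+\sum_{J\subsetneq I}\cA_{I\setminus J}\cL^JW\Bigr).
\]
We estimate $g'$ in $H^{-1}$ and then in the time norm. The first term contributes at most $C\kappa\Gamma$, and the mixed words $J$ at most $C\kappa(\Gamma+\Xi)$, by \eqref{sumbeta}. Only one word $J$ which is not mixed contributes, namely the one consisting of all $i$ zeros of $I$. With $k=|I|-i\ge1$, its contribution is at most
\[
C(C\kappa)^k\frac{k!\,(i+1)!}{(i+k)!}\,\Gamma\le C\kappa\Gamma
\]
by \eqref{pure}. Next, $\pi_I=Z_j\cdot\tilde\cL^{I'}(g+\cA W)/|I|!$, and here the factor $1/|I|$ compensates for the factor $i+1$ in \eqref{pure}. Thus $e_0=\|g'\|_{H^{-1}}+\|\pi_I\|_{H^{-1}}$ satisfies $\|e_0\|_l\le C\kappa(\Gamma+\Xi)$.

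By \eqref{necas}, we have $\|\pi_I\|\le C(\|\nabla W_I\|+e_0)$, while testing with $W_I$ gives
\[
\|\nabla W_I\|^2\le2\langle\pi_I,\dive W_I\rangle+Ce_0^2+Ce_0\|W_I\|.
\]
This proves \eqref{stokes} with $e=C(\kappa^{-1/2}e_0+\kappa^{1/2}\|W_I\|)$, and $\|e\|_l\le C\sqrt\kappa(\Gamma+\Xi)$. By the Cauchy--Schwarz inequality, \eqref{stokes} implies
\[
\|\pi_I\|+\|\nabla W_I\|\le C\bigl(\min\{\|\pi_I\|,\|\dive W_I\|\}+e\bigr).
\]
Hence $\Xi\le C\Gamma+C\sqrt\kappa\,\Xi$, and $\Xi\le C\Gamma$ for small $\kappa$.
\end{proof}

\subsection{The acoustic components}

\begin{Lemma}\label{Lac}
For $l\in\{1,2\}$ and a mixed $I$ with $|I|\le n$, we have
\[
\|p_I\|_l+\|\QQ w_I\|_l\le C\bigl(\sqrt\kappa\,|U|_{l,n}+|H|_{l,n}\bigr).
\]
\end{Lemma}

\begin{proof}
Write $I=(j,I')$ with $j\ge1$. Since $w_{I'}\times Z_j\in H^1_0$, its curl lies in $L^2_\sigma$. By \eqref{Lie} and \eqref{lin2},
\[
\|\QQ w_I\|_l\le\frac{C\kappa}{|I|!}\|Z^{I'}Z_0\varrho\|_l\le C\kappa\bigl(|U|_{l,n}+|H|_{l,n}\bigr).
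\]

Next, apply Lemma~\ref{Lstokes} to \eqref{lin2}, with $\pi=p$ and $W=\mu w$. Then $\Gamma\le C(|U|_{l,n}+|H|_{l,n})$. We have $\dive W_I=-\mu\eps\,\partial_t\varrho_I$ and $p_I=a_0^{-1}\varrho_I+e'$, where $\|e'\|_l\le C(\kappa|U|_{l,n}+|H|_{l,n})$ by \eqref{equiv}. Inserting this in \eqref{stokes} and absorbing $\nabla W_I$, we get the relaxation inequality
\[
\mu\eps\frac d{dt}\|a_0^{-1/2}\varrho_I\|^2+C^{-1}\|a_0^{-1/2}\varrho_I\|^2\le C\bigl(e^2+\|e'\|^2\bigr).
\]
For $l=1$ we integrate against $e^{2(t-s)}$, and the first term gives a nonnegative contribution. For $l=2$ we use the comparison principle. In both cases, $\|\varrho_I\|_l\le C(\|e\|_l+\|e'\|_l)$.
\end{proof}

\subsection{The integrated momentum equation}
From now on, let
\[
W=\nu\int_{-\infty}^tw\,ds,\qquad \pi=\frac1\eps\int_{-\infty}^tp\,ds,\qquad \Pi=\pi-(1+\lambda)\dive W,\qquad Y=\curl\curl W.
\]
Thus $Z_0\Pi$ is the effective viscous flux (cf.~\cite{H}), while $Y$ carries the boundary layers. Integrating \eqref{lin2}, we obtain $\dive W=-\mu\varrho$ and $\nabla\pi-\cA W=h-r_0w$, that is,
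\begin{equation}\label{int}
r_0w+Y+\nabla\Pi=h.
\end{equation}
We abbreviate $\cR=\|U\|_{1,50}+\|U\|_{2,11}+\|H\|_A$.

\begin{Lemma}\label{LPi}
We have
\[
\|\nabla\Pi\|_{2,9}+\|Y\|_{2,9}+\sum_{j=0}^{18}\|Z_j\Pi\|_{4,6}+\|Y\cdot\nabla\psi\|_{4,6}+\|w\cdot\nabla\psi\|_{4,6}\les\cR.
\]
\end{Lemma}

\begin{proof}
We apply Lemma~\ref{Lstokes} with $l=2$ and $g=h-r_0w$. Since $|W|_{2,n}\le|w|_{1,n}$ and $\dive W=-\mu\varrho$, we have $\Gamma\le C(|U|_{1,n}+|U|_{2,n}+|H|_{2,n})$. With Lemma~\ref{Lcomm}, this gives $|\nabla W|_{2,n-1}+|Z_j\pi|_{2,n-1}\le Cn\Gamma$ for $j\ge1$. Together with
\begin{equation}\label{flux}
Z_0\Pi=p+(1+\lambda)\mu Z_0\varrho,
\end{equation}
we get $\|\nabla W\|_{2,10}+\|Z_j\Pi\|_{2,10}\les\cR$ for all $j\ge0$.

The identity
\begin{equation}\label{curln}
\nabla\psi\cdot\curl\zeta=\sum_k(e_k\times\nabla\psi)\cdot\nabla\zeta_k
\end{equation}
involves only conormal derivatives. With $\zeta=\curl W$, it shows that $\|Y\cdot\nabla\psi\|_{2,9}\les\cR$. Then \eqref{int} bounds $\nabla\psi\cdot\nabla\Pi$, Lemma~\ref{Lvf} bounds $\nabla\Pi$, and \eqref{int} bounds $Y$. The remaining estimates follow from \eqref{sob} and \eqref{normal}, since $\dive Y=0$ and $\dive w=-Z_0\varrho$.
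\end{proof}

\subsection{The solenoidal component}

\begin{Lemma}\label{Lsol}
For all $n$, we have
\begin{align}
|U|_{1,n}&\le C\bigl(\cE_{1,n}+|H|_{1,n}\bigr),\label{U1}\\
|U|_{2,n}&\le C\bigl(\cE_{2,n}+|H|_{2,n}+|Y|_{2,n}\bigr).\label{U2}
\end{align}
\end{Lemma}

\begin{proof}
Let $I$ be mixed, with $|I|\le n$. Applying $\tilde\cL^I/|I|!$ to the momentum equation, we get
\begin{equation}\label{mom}
\partial_t(r_0w_I+g_1)+\eps^{-1}\nabla p_I-\nu\cA w_I=\frac\nu{|I|!}\sum_{J\subsetneq I}\cA_{I\setminus J}\cL^Jw,
\end{equation}
where $\|g_1\|_1\le C(\kappa|U|_{1,n}+|H|_{1,n})$. For $s\le t$, solve the backward Stokes problem
\[
r_0\partial_s\varphi+\nu\Delta\varphi-\nabla\varpi=e^{2(t-s)}w_I,\qquad \dive\varphi=0,\qquad \varphi|_{\partial\Omega}=0,\qquad \varphi(t)=0.
\]
Testing with $e^{2(s-t)}\partial_s\varphi$ bounds $e^{s-t}\partial_s\varphi$ in $L^2_{s,x}$, and integration from $t$ then bounds $e^{s-t}\varphi$. The stationary estimate $\|\varphi\|_{H^2}+\|\nabla\varpi'\|\le C(\|\Delta\varphi-\nabla\varpi'\|+\|\varphi\|)$ for the Stokes operator \cite{G} now gives
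\[
\bigl\|e^{s-t}\bigl(\|\partial_s\varphi\|+\nu\|\varphi\|_{H^2}+\|\nabla\varpi\|\bigr)\bigr\|_{L^2_s}\le C\|w_I\|_1.
\]
We test \eqref{mom} with $\varphi$, which removes the pressure. Since $\varphi$ and all $\cL^Jw$ vanish on $\partial\Omega$, we may move both derivatives of the viscous terms onto $\varphi$. There is no contribution from $s=-\infty$, as $K\ge2$. Therefore,
\[
\|w_I\|_1^2=-\int_{-\infty}^t\Bigl(\langle\QQ w_I,\nabla\varpi\rangle+\langle g_1,\partial_s\varphi\rangle+\frac\nu{|I|!}\sum_{J\subsetneq I}\langle\cL^Jw,\cA_{I\setminus J}^*\varphi\rangle\Bigr)ds.
\]
By \eqref{sumbeta}, we get $\|w_I\|_1\le C(\|\QQ w_I\|_1+\kappa|U|_{1,n}+|H|_{1,n})$.

For $l=2$, we apply $\tilde\cL^I/|I|!$ to \eqref{int} and test with $\PP w_I$. This gives
\[
\|w_I\|_2\le C\bigl(\|\QQ w_I\|_2+\kappa|U|_{2,n}+|H|_{2,n}+|Y|_{2,n}\bigr).
\]
In both cases we use Lemma~\ref{Lac} and \eqref{equiv}, and take the maximum over $I$. The words which are not mixed contribute $\cE_{l,n}$, and the term $C\sqrt\kappa\,|U|_{l,n}$ is absorbed.
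\end{proof}

\section{Boundary layer estimates}\label{sec6}

\subsection{A Morrey estimate for the heat equation}
The next lemma is proven by Campanato's comparison method \cite{Ca}.

\begin{Lemma}\label{Lheat}
Let $g$ and $g_i$ be bounded functions of time with values in $H^1_0$, and let $\partial_tg$, $\xi$, and $\partial_t\xi$ be bounded with values in $L^2$. Suppose that
\[
\partial_t(r_0g-\xi)-\nu\Delta g=\nu\sum_i\cB_ig_i+\nu\eta,
\]
where the $\cB_i$ are finitely many second order operators whose coefficients have $C^2$ norms $\beta_i$. Then
\[
\|g\|_3\le C\Gamma+C\|g\|_2,\qquad \Gamma=\|\xi\|_3+\sum_i\beta_i\|g_i\|_3+\|\eta\|_{L^\infty_tH^{-1}}.
\]
\end{Lemma}

\begin{proof}
Rescaling time, we may assume that $\nu=1$. Fix $s\le t$, and write $\cC_\delta=\cC_\delta(s)$ and $\Theta(\delta)=\delta^{-3/2}\|g\|_{L^2(\cC_\delta)}$. Let $\chi_\delta$ be a cutoff which equals $1$ on $\cC_{\delta/2}$ and vanishes near the bottom of $\cC_\delta$ and near $\{d=\delta\}$. Let $g^1$ solve
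\[
r_0\partial_tg^1-\Delta g^1=\partial_t(\chi_\delta\xi)+\sum_i\cB_i(\chi_\delta g_i)+\eta\quad\text{in }\cC_\delta,
\]
with zero initial and lateral data. Let $\varphi$ solve $-r_0\partial_t\varphi-\Delta\varphi=g^1$, with zero final and lateral data. After a dilation by $1/\delta$, the set $\Omega_\delta$ is uniformly smooth and has unit width. Testing with $\partial_t\varphi$, and using the Poincar\'e inequality and $H^2$ regularity, we thus get
\[
\|\partial_t\varphi\|_{L^2(\cC_\delta)}+\sum_{k=0}^2\delta^{k-2}\|\nabla^k\varphi\|_{L^2(\cC_\delta)}\le C\|g^1\|_{L^2(\cC_\delta)}.
\]
We test the equation for $g^1$ with $\varphi$ and move all derivatives onto $\varphi$. The term with $\eta$ contributes $C\delta^2\|\eta\|_{L^\infty H^{-1}}\|g^1\|_{L^2(\cC_\delta)}$. Hence $\|g^1\|_{L^2(\cC_\delta)}\le C\delta^{3/2}\Gamma$.

The function $g^2=g-g^1$ solves $r_0\partial_tg^2=\Delta g^2$ in $\cC_{\delta/2}$ and vanishes on $\partial\Omega$. The local boundary gradient estimate gives
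\[
|g^2(s',x)|^2\le C\,\frac{d(x)^2}{\delta^2}\,\delta^{-5}\iint_{\cC_{\delta/2}\cap\{|y-x|<\delta\}}|g^2|^2,\qquad (s',x)\in\cC_{\delta/4}.
\]
Integrating over $\cC_{\theta\delta}$, with $\theta\le1/4$, we get $\|g^2\|_{L^2(\cC_{\theta\delta})}\le C\theta^{5/2}\|g^2\|_{L^2(\cC_{\delta/2})}$. Consequently,
\[
\Theta(\theta\delta)\le C\theta\,\Theta(\delta)+C\theta^{-3/2}\Gamma.
\]
Fix $\theta$ with $C\theta\le1/2$. Since $\Theta(\delta)\le C\|g\|_2$ for $\theta\delta_0\le\delta\le\delta_0$, the lemma follows by iteration.
\end{proof}

\subsection{Pointwise estimates}

\begin{Lemma}\label{Lpt}
We have $\|U\|_{3,6}+\|U\|_{4,2}+\|Y\|_{4,2}\les\cR$.
\end{Lemma}

\begin{proof}
\emph{The pressure}: By \eqref{flux},
\[
(1+\lambda)\mu\eps\,\partial_t\varrho+a_0^{-1}\varrho=Z_0\Pi-a_0^{-1}h_0.
\]
The solution operator of this ordinary differential equation is dominated by a convolution in time with a kernel of mass at most $C$. Hence it is bounded for the norms with $l=3,4$. Applying $Z^I/|I|!$ and using \eqref{equiv}, we get
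\[
|\varrho|_{l,n}\le C\bigl(|Z_0\Pi|_{l,n}+|h_0|_{l,n}+\kappa|\varrho|_{l,n}\bigr).
\]
By Lemma~\ref{LPi}, we conclude that $\|p\|_{3,6}+\|p\|_{4,2}\les\cR$.

\emph{The velocity in the Morrey norm}: Fix $j\ge1$, and let $g=T_j\cdot w$. We multiply \eqref{int} by $T_j$, differentiate in time, and use $\curl\curl w=-\nabla Z_0\varrho-\Delta w$. This gives
\[
\partial_t(r_0g-\xi)-\nu\Delta g=\nu\eta,\qquad \xi=T_j\cdot h-T_j\Pi,\qquad \eta=T_jZ_0\varrho+\cB w,
\]
where $\cB w=T_j\cdot\Delta w-\Delta(T_j\cdot w)$ is of the first order. Apply $Z^I/|I|!$ with $|I|\le n$. In Lemma~\ref{Lheat}, the commutator with $r_0$ is added to $\xi$, and the commutator with $\Delta$ gives the terms $\cB_ig_i$. By \eqref{sumbeta} and \eqref{equiv}, we obtain
\[
|g|_{3,n}\le C\kappa|g|_{3,n}+C\bigl(|\xi|_{3,n}+|T_jZ_0\varrho|_{2,n}+|w|_{2,n}\bigr).
\]
Thus $\|T_j\cdot w\|_{3,6}\les\cR$ by Lemma~\ref{LPi}, and \eqref{int} gives the same bound for $T_j\cdot Y$. The normal components are bounded in Lemma~\ref{LPi}, so Lemma~\ref{Lvf} yields
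\begin{equation}\label{mor}
\|w\|_{3,6}+\|Y\|_{3,6}\les\cR.
\end{equation}

\emph{The velocity in $L^\infty$}: We have $\partial_tY=\nu\curl\curl w$. Since $\psi\partial_i$ is a combination of the $T_j$, Lemma~\ref{Lcomm} gives
\begin{equation}\label{dtY}
\frac1{|I|!}\bigl\|\nu^{-1}\psi^2\partial_tZ^IY\bigr\|_l\les(1+n)^2|w|_{l,n+2},\qquad |I|\le n.
\end{equation}
On the part of $\cC_\delta(s)$ where $d>\delta/4$, we use as coordinates $\nu s'/\delta^2$, the nearest boundary point, and $d/\delta$. Their measure is comparable to $\nu\delta^{-3}ds'\,dx$, and the spatial coordinate fields are generated by the $T_j$, uniformly in $\delta$. The embedding $H^1_tH^2_x\subseteq L^\infty$ in these coordinates, and the usual Sobolev inequality for $d\ge\delta_0/2$, give
\[
\|g\|_4\le C\sum_J\bigl(\|T^Jg\|_3+\|\nu^{-1}\psi^2\partial_tT^Jg\|_3+\|T^Jg\|_2\bigr),
\]
with the sum over spatial words of length at most two. Taking $g=Z^IY$ and using \eqref{dtY}, \eqref{mor}, and Lemma~\ref{LPi}, we get
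\[
\|Y\|_{4,2}\les\|Y\|_{3,4}+\|w\|_{3,6}+\|Y\|_{2,4}\les\cR.
\]
Finally, \eqref{int} bounds $\|T_j\cdot w\|_{4,2}$, and Lemma~\ref{LPi} bounds the normal component of $w$.
\end{proof}

\subsection{Proof of the main lemma}

\begin{proof}[Proof of Lemma~\ref{L0}]
We now fix $\kappa$ so small that all the preceding estimates hold. By \eqref{U1}, we have $\|U\|_{1,50}\les\cE+\|H\|_A$. In view of Lemma~\ref{Lpt}, we need the same bound for $\|U\|_{2,11}$.

For $\delta\le1$, we estimate $Y$ pointwise in $\Omega_\delta$, and by integrating \eqref{dtY} in time outside $\Omega_\delta$. This gives
\[
|Y|_{2,n}\les\delta^{1/2}|Y|_{4,n}+\delta^{-2}(1+n)^2|w|_{1,n+2}.
\]
Choose $\delta=\vartheta^2(1+n)^{-18}$, where $\vartheta\in(0,1]$. Then
\[
\sum_{n\le N}(1+n)^{11}z^n|Y|_{2,n}\les\vartheta\|Y\|_{4,2}+\vartheta^{-4}\|w\|_{1,50}\les\vartheta\cR+\vartheta^{-4}\|U\|_{1,50}.
\]
We insert this in \eqref{U2} for $n\le N$. For $N<n\le N+11$, we use instead $\|g\|_2^2\le2\eps^{-1}\|g\|_1\|Z_0g\|_1$ and $\eps^{-1}\le n$, which give $|U|_{2,n}\les(1+n)^2|U|_{1,n+1}$. Altogether,
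\[
\|U\|_{2,11}\les\vartheta\|U\|_{2,11}+\vartheta^{-4}\bigl(\cE+\|H\|_A\bigr).
\]
The left side is finite since $N<\infty$, so we may absorb it by choosing $\vartheta$ small. Thus $\|U\|_A\les\cE+\|H\|_A$. The bound for $\sigma[w]$ follows from Lemma~\ref{Lhardy} and $\dive w=-Z_0\varrho$.
\end{proof}

\section{Proof of the existence theorem}\label{sec7}

\subsection{The linear problem for fixed parameters}
The constants in the following lemma may depend on $\eps$ and $\nu$.

\begin{Lemma}\label{Lqual}
Let $E=\operatorname{diag}(a,rI_3)$ be a matrix function of $(t,x)$ which is bounded from above and below by positive constants. Suppose that, for all $I$, the function $Z^IE$ is bounded, $Z^I\partial_tE$ is $O(e^{Kt})$ in $L^\infty$, and $Z^IG$ is $O(e^{Kt})$ in $L^2\cap L^\infty$. Then
\[
E\partial_tU+\eps^{-1}LU-\nu\cA U=G,\qquad w|_{\partial\Omega}=0,
\]
has a unique solution with the regularity required in Lemma~\ref{L0}.
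\end{Lemma}

\begin{proof}
We have the energy inequality
\begin{equation}\label{energy}
\tfrac12\tfrac d{dt}\langle EU,U\rangle+\nu\|\nabla w\|^2\le\langle G+\tfrac12\partial_tE\,U,U\rangle,
\end{equation}
and $\|\partial_tE\|_{L^\infty}$ is integrable in time. The Galerkin method, started from zero at a time tending to $-\infty$, thus gives a unique solution with $\|U(t)\|+\|\nabla w\|_{L^2(-\infty,t;L^2)}=O(e^{Kt})$. This remains true when the momentum source is only in $H^{-1}$.

We next take difference quotients, first in time and then along the flows of the $T_j$. These flows preserve $\Omega$ and the volume. By \eqref{Lie}, pulling back $w$ as a vector field and the momentum equation as a one-form leaves $L$ unchanged. In the case of time quotients, the new term of top order has an integrable coefficient. In the case of spatial quotients, the new sources are $\partial_tU$ times bounded functions, and second derivatives of $w$, which lie in $H^{-1}$. By induction on the number of spatial derivatives, all $Z^IU$ obey the energy bound. Using one more time derivative, we see that $Z^Iw=O(e^{Kt})$ in $H^1_0$, and hence in $L^\infty$ by \eqref{sob}.

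Finally, let $\Theta=p-(1+\lambda)\mu\dive w$. The momentum equation and \eqref{curln} give $Z^I\nabla\Theta=O(e^{Kt})$ in $L^2$, so $Z^I\Theta=O(e^{Kt})$ in $L^\infty$. If $G_0$ is the first component of $G$, then
\[
(1+\lambda)\mu\eps\,a\,\partial_tp+p=\Theta+(1+\lambda)\mu\eps\,G_0,
\]
and the same bound for $Z^Ip$ follows by induction on $|I|$.
\end{proof}

\subsection{The fixed point map}
We use the weights of the abstract Cauchy--Kovalevskaya theorem \cite{As}. Let
\[
\tau(t)=\tau\bigl(3-e^{K(t-t_0)}\bigr),\qquad \omega=\tau(t)-z,\qquad \theta=M/K,
\]
and define
\[
\tn{g}_k=\sup\bigl\{\omega^{1/2}m(t)^{-1}\|g\|_{A^k}:\ t\le t_0,\ \tau\le z<\tau(t)\bigr\},\qquad \tn g=\tn g_0.
\]
Integrating $z\partial_z\|g\|_{A^{k-1}}\le\|g\|_{A^k}$ from $z=\tau$, and comparing the radii $z$ and $z+\omega/2$, we get
\begin{equation}\label{CK}
\|g\|_{A^{k-1}}\les m\tn g_k,\qquad (1+z\partial_z)\|g\|_{A^k}\les m\,\omega^{-3/2}\tn g_k.
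\end{equation}
If $N=\infty$, the left side of the second inequality equals $\|g\|_{A^{k+1}}$. Since $\dot\tau(t)=-\tau m/\theta$, we also have
\begin{equation}\label{gain}
\int_{-\infty}^tm\,\omega^{-3/2}\,ds\les\theta\,\omega^{-1/2}.
\end{equation}

Let $D\ge1$ be a constant to be determined. Let $\mathcal K$ be the set of pairs $(\bar U,\bar\Sigma)$, smooth on $(-\infty,t_0]\times\Omega$, such that
\[
\tn{\bar U}+\tn{\sigma[\bar w]}_{-1}\le D,\qquad \tn{\bar\Sigma}\le1/M,
\]
with $N=\infty$. This set is convex, and it is compact for the locally uniform convergence of all derivatives. We choose $c_0$ in \eqref{small} after $D$, so that $D^2\theta$ and $D\eps M$ are as small as needed.

Given $(\bar U,\bar\Sigma)\in\mathcal K$, put $\bar u=\bar U+b$ and $\bar\cT=(\bar v-V)\cdot\nabla$. We first define
\[
\Sigma=-\int_{-\infty}^t\bar\cT(S_0+\bar\Sigma)\,ds,\qquad S=S_0+\Sigma,\qquad E=E(S,0).
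\]
Writing $E(S,y)=E(S,0)+yE^1(S,y)$, we then let $U$ be the solution, given by Lemma~\ref{Lqual}, of
\begin{equation}\label{iter}
E\partial_tu+\eps^{-1}LU-\nu\cA U=F+\nu\cA b+G,\qquad u=U+b,
\end{equation}
where
\[
G=-\bar p\,E^1(S,\eps\bar p)Z_0\bar u-E(S,\eps\bar p)\bar\cT\bar u.
\]
A fixed point of the map $(\bar U,\bar\Sigma)\mapsto(U,\Sigma)$ solves \eqref{NS}--\eqref{BC}.

\subsection{Analytic estimate of the entropy}
In this subsection, $N=\infty$. We apply \eqref{transport} to $\bar w$ and to $BV-V$. The coefficients $c_j[BV-V]$ are combinations of the components of $V$. Multiplication by them has norm $\les m$ for every $\|\cdot\|_{l,q}$, since $z\le\tau_0/2$. Hence \eqref{prod} and \eqref{CK} give
\begin{equation}\label{Tg}
\|\bar\cT g\|_A\les Dm^2\omega^{-3/2}\tn g,\qquad \|\bar\cT g\|_{4,0}\les Dm^2\tn g.
\end{equation}
We estimate $\bar\cT S_0=\bar v\cdot\nabla S_0-V\cdot\nabla S_0$ directly by \eqref{src}, and obtain
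\[
\|\partial_t\Sigma\|_A\les D\bigl(m\,\omega^{-1/2}+M^{-1}m^2\omega^{-3/2}\bigr),\qquad \|\partial_t\Sigma\|_{4,0}\les Dm.
\]
Integrating in time and using \eqref{gain}, we get $\tn\Sigma\les D\theta/M$. In particular, $\tn\Sigma\le1/M$.

Since $\|\Sigma\|_{4,0}\les D\theta$ and $\|\eps\bar p\|_{4,0}\les D\eps M$, we may use \eqref{comp}. With \eqref{prod} and \eqref{Tg}, we arrive at
\begin{equation}\label{coef}
\begin{aligned}
&\|E-E_0\|_A\les D\theta\,\omega^{-1/2},&&\|E-E_0\|_{4,0}\les D\theta,\\
&\|\partial_tE\|_A\les Dm\,\omega^{-3/2},&&\|\partial_tE\|_{4,0}\les Dm,\qquad \|G\|_A\les D^2m^2\omega^{-3/2}.
\end{aligned}
\end{equation}
In particular, Lemma~\ref{Lqual} applies to \eqref{iter}.

\subsection{The velocity and pressure estimates}
Now let $N<\infty$, so that $X=\tn U$ is finite. By \eqref{src}, we have $\tn u\les1+X$. The equation \eqref{iter} is of the form \eqref{lin}, with
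\[
H=\int_{-\infty}^t\bigl(F+\nu\cA b+G+\partial_tE\,u\bigr)ds-(E-E_0)u-E_0b.
\]
By Lemma~\ref{Lprod}, \eqref{src}, \eqref{CK}, \eqref{gain}, and \eqref{coef},
\begin{equation}\label{Hest}
\|H\|_A\les\bigl(1+D^2\theta+D\theta X\bigr)\,m\,\omega^{-1/2}.
\end{equation}

To estimate $\cE$, write $g_n=Z_0^ng/n!$. Then
\[
E\partial_tU_n+\eps^{-1}LU_n-\nu\cA U_n=(F+\nu\cA b)_n-E\partial_tb_n+G_n-\sum_{i=1}^n\frac i{n-i+1}(\partial_tE)_{n-i}\,u_i.
\]
The last sum has no negative power of $\eps$, because one factor $\eps$ has been moved from $Z_0E$ onto $\partial_tu$. We use \eqref{energy}, \eqref{src}, and the last statement of Lemma~\ref{Lprod}. For $l=1,2$, they give
\[
\|U_n\|_l\les m\tau_0^{-n}+\int_{-\infty}^t\Bigl(|G|_{l,n}+\sum_{i\le n/2}\bigl((1+n)|\partial_tE|_{4,i}|(u,U)|_{l,n-i}+|\partial_tE|_{l,n-i}|u|_{4,i}\bigr)\Bigr)ds.
\]
Since $z\le1/2$, replacing $\cE_{l,n}$ by $\|U_n\|_l$ in the definition of $\cE$ changes it by at most a constant factor. Summing in $n$, we get
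\[
\cE\les m+\int_{-\infty}^t\bigl(\|G\|_A+\|\partial_tE\|_{4,0}(1+z\partial_z)\|(u,U)\|_A+\|\partial_tE\|_A\|u\|_{4,0}\bigr)ds.
\]
By \eqref{CK}, \eqref{gain}, and \eqref{coef}, this is bounded by the right side of \eqref{Hest}. Lemma~\ref{L0} now yields
\begin{equation}\label{close}
X+\tn{\sigma[w]}_{-1}\le C_2\bigl(1+D^2\theta+D\theta X\bigr),
\end{equation}
where $C_2\ge1$ does not depend on $D$ or $N$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Set $D=4C_2$, and take $c_0$ so small that $D^2\theta\le1$ and $C_2D\theta\le1/2$. Then \eqref{close} gives $X+\tn{\sigma[w]}_{-1}\le D$. Letting $N\to\infty$, we see that the map sends $\mathcal K$ into itself.

The map is continuous. Indeed, along a convergent sequence in $\mathcal K$, the functions $\Sigma$, $E$, and $G$ converge locally. By \eqref{energy}, every limit point of the corresponding $U$ solves the limiting problem \eqref{iter}, including the boundary condition, and that solution is unique. The Schauder--Tychonoff theorem gives a fixed point. Taking $z=\tau$, we obtain \eqref{bound} with $\tau_1=\kappa\tau$.

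For the uniqueness, the constants may depend on $\eps$, $\nu$, and $M$. Let $(u',S')$, with $u'=(p',v')$, be the difference of two solutions, and let $E$ be the coefficient matrix of the first one. Each solution satisfies $|\partial_tu|+|\cT u|+\psi|\nabla(u,S-S_0)|\le Cm$, and $\|v'/\psi\|\le C\|v'\|_{H^1}$. We integrate the transport terms by parts using \eqref{transport}, and get
\begin{align*}
\tfrac d{dt}\langle Eu',u'\rangle+2\nu\|\nabla v'\|^2&\le Cm\|u'\|\bigl(\|u'\|+\|S'\|+\|\nabla v'\|\bigr),\\
\tfrac d{dt}\|S'\|^2&\le C\|S'\|\bigl(\|v'\|+m\|S'\|+m\|\nabla v'\|\bigr).
\end{align*}
Thus $y=m^{-1}\langle Eu',u'\rangle+\|S'\|^2$ satisfies $\dot y\le Cm^{1/2}y$ and $y(-\infty)=0$, whence $y=0$.
\end{proof}

\section{Proof of the convergence theorem}\label{sec8}

In this section, the constants may also depend on $M$ and $K$. We first prove uniqueness for the limit system by Yudovich's argument \cite{Y}.

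\begin{Lemma}\label{Luniq}
The system \eqref{Euler} has at most one conormally analytic solution.
\end{Lemma}

\begin{proof}
Let $(v',S')$ be the difference of two solutions, and let $\mathcal P'$ be the difference of the left sides of the first equation in \eqref{Eint}. Set $g=(v'/m,S')$ and $\|g\|_*=\|g\|+\sum_{j\ge1}\|T_jg\|$. Since $v'\in L^2_\sigma$, the identity \eqref{nid} and Hardy's inequality give $\|c_j[v']\|\le C\|v'\|_*$. By \eqref{transport} and \eqref{Eint},
\[
m^{-1}\|\mathcal P'\|+\|S'\|\le Cy,\qquad y(t)=\int_{-\infty}^tm\|g\|_*\,ds.
\]
Pairing $\mathcal P'$ with $v'$ gives $\|v'\|\le C(\|\mathcal P'\|+m\|S'\|)$, and hence $\|g\|\le Cy$.

Each $T_j$ generates a unitary group on $L^2$, so $\|T_jg\|\le\|g\|^{1-1/n}\|T_j^ng\|^{1/n}\le Cn\,y^{1-1/n}$ by \eqref{bound}. Thus $\dot y\le Cn\,m\,y^{1-1/n}$ for every $n$. If $y(t_1)=0$, where $t_1\ge-\infty$, then $y(t)\le(C\int_{t_1}^tm)^n$. Letting $n\to\infty$, we get $y=0$ as long as $C\int_{t_1}^tm<1$. Finitely many such steps reach $t_0$.
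\end{proof}

Now let $(u_k,S_k)$ be the solutions in Theorem~\ref{T2}. By \eqref{bound} and \eqref{transport}, all conormal derivatives of $S_k$ and $\partial_tS_k$ are bounded. Along a subsequence, $S_k\to S$ in $C^\infty(\Omega)$, locally uniformly in time, and $S(t)$ is analytic in $\Omega$. Particles travel a distance at most $C\int m$, so $|S(t,x)|\le C(1+|x|)^{-1-\zeta}$. By interpolation, $\nabla S$ and $\nabla^2S$ are $o(1/|x|)$ at infinity.

The next lemma is the analog of the local energy decay in \cite{MS,A1}. We prove it by freezing the coefficients and using the RAGE theorem, which was applied to Mach limits in \cite{F}.

\begin{Lemma}\label{Ldecay}
Along a further subsequence, $p_k\to0$ in $L^2((t_1,t_0)\times(\Omega\cap B_R))$ for all $t_1$ and $R$.
\end{Lemma}

\begin{proof}
Fix $t$, and let $a$, $r$, $E$ be evaluated at $(S(t),0)$. The operator $\mathcal G=E^{-1}L$ is skew-adjoint on $L^2(E\,dx)$, with the domain
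\[
\{(p,w)\in H^1\times L^2:\ \dive w\in L^2,\ w\cdot\mathbf n=0\}.
\]
On its kernel, $p=0$. If $\mathcal G(p,w)=i\beta(p,w)$ with $\beta\ne0$, then $\varphi=r^{-1/2}p\in L^2$ solves
\[
\Delta\varphi+\bigl(\beta^2ar-r^{1/2}\Delta r^{-1/2}\bigr)\varphi=0.
\]
The coefficient is a positive constant plus $o(1/|x|)$. By Kato's theorem \cite{K1}, an $L^2$ solution of such an equation vanishes near infinity, and by analyticity $\varphi=0$. Thus $\mathcal G$ has no nonzero eigenvalue.

The map $(p,w)\mapsto p|_{\Omega\cap B_R}$ is compact from the domain of $\mathcal G$ to $L^2$. The RAGE theorem \cite[Theorem~XI.115]{RS} then states that the solutions $U(s)=e^{-s\mathcal G}U(0)$ satisfy
\begin{equation}\label{rage}
\frac1\ell\int_0^\ell\|p(s)\|^2_{L^2(\Omega\cap B_R)}\,ds\le\gamma(\ell,t)\bigl(\|U(0)\|^2+\|\mathcal GU(0)\|^2\bigr),
\end{equation}
where $\gamma(\ell,t)\to0$ as $\ell\to\infty$.

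By \eqref{data} and Fubini's theorem, $t\mapsto\int_t^{t+\eps_k\ell}\phi_k$ has $L^1$ norm at most $\eps_k\ell M$. Along a subsequence, it tends to zero for almost every $t<t_0$ and all $\ell\in\mathbb N$. Fix such $t$ and $\ell$. By \eqref{bound}, the functions $U_k(t+\eps_ks)$, where $s\in[0,\ell]$, are bounded in $L^2\cap L^\infty$ together with all their $s$ derivatives and conormal derivatives. Thus they are precompact in $L^2([0,\ell]\times(\Omega\cap B_R))$. Also, $\dive w_k$ is bounded in $L^2$ by \eqref{NS}, so the condition $w\cdot\mathbf n=0$ passes to the limit.

Multiply \eqref{NS} by $\eps_k$. The transport term, the viscous term, $\eps_kF_k$, and $\eps_k\partial_tb_k$ tend to zero in the sense of distributions in $(s,x)$. Hence every limit point solves $\partial_sU+\mathcal GU=0$, with $\|U(0)\|+\|\mathcal GU(0)\|\le C$. By \eqref{rage}, the function
\[
\gamma_\ell(t)=\limsup_{k\to\infty}\frac1\ell\int_0^\ell\|p_k(t+\eps_ks)\|^2_{L^2(\Omega\cap B_R)}\,ds
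\]
tends to zero as $\ell\to\infty$ for almost every $t$. It is also bounded. Fatou's lemma gives
\[
\limsup_{k\to\infty}\int_{t_1}^{t_0}\|p_k\|^2_{L^2(\Omega\cap B_R)}\,dt\le\int_{t_1}^{t_0}\gamma_\ell\,dt,
\]
and the right side tends to zero by the dominated convergence theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Since $T_0^2p_k$ is bounded, Lemma~\ref{Ldecay} and interpolation show that $T_0p_k\to0$ locally in $L^2$. By the first component of \eqref{NS}, we get $\dive v_k\to0$ in $L^1_{\rm loc}$. Let $r_k=r(S_k,0)$, $\cF_k=\int_{-\infty}^tf_k\,ds$, and $r(S,y)=r(S,0)+yr^1(S,y)$. The momentum equation gives
\begin{equation}\label{Pk}
\partial_t\PP(r_kv_k-\cF_k)=-\PP\bigl(\cT_k(r_kv_k)+p_k\,r^1(S_k,\eps_kp_k)(T_0+\eps_k\cT_k)v_k\bigr)+\nu_k\PP\cA v_k.
\end{equation}
When tested with a compactly supported smooth solenoidal field, the right side is $O(m)$. Along a subsequence, $\PP(r_kv_k-\cF_k)(t)$ therefore converges weakly in $L^2$ for every $t$, to a limit $\mathcal P(t)$. We may also assume that $p_k(t)$ and $\dive v_k(t)$ tend to zero in $L^1_{\rm loc}$ for almost every $t$.

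For almost every $t$, any weak limit point $v$ of $v_k(t)$ satisfies
\[
v-BV(t)\in L^2_\sigma,\qquad \PP\bigl(r(S(t),0)v-\cF(t)\bigr)=\mathcal P(t).
\]
These conditions determine $v$, as $r>0$. Hence $v_k(t)$ converges weakly, and by \eqref{bound} also in $C^\infty(\Omega)$. Passing to the limit in \eqref{Pk} and in the entropy equation, we find that $(v,S)$ is a conormally analytic solution. By Lemma~\ref{Luniq}, it does not depend on the subsequence. The stated convergence follows from \eqref{bound} and the dominated convergence theorem, applied first in $(t,x)$ and then in the sum over $I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
We have $\int\chi=1$ and $|\chi^{(i)}(s)|\le Ci!\,e^{-2|s|}$. After reducing $\tau_0$, the first condition in \eqref{data} thus holds with $\phi=C_3\eps^{-1}e^{-2|t|/\eps}$. If $K\le1/\eps$, then $\int_{-\infty}^t\phi\le C_3e^{Kt}$ for all $t$. We take $M=eC_3$, $K=\max\{2,M/c_0\}$, and $t_0=\eps_0=1/K$. Then \eqref{data} and \eqref{small} hold.

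The limiting data are $V=1_{t>0}V_0$ and $\cF=1_{t>0}r_0v_0$. By Lemma~\ref{Luniq}, the limit is at rest for $t<0$. Its initial value is obtained by letting $t\to0^+$ in \eqref{Eint}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
The potential flow $v=\nabla\Phi$, where $\Phi=\sum V_i\Phi_i$, is a conormally analytic solution. Thus it is the limit. The force on the obstacle is $\mathcal D_k=-\int_{\partial\Omega}\mathbb T_k\mathbf n$, where
\[
\mathbb T_k=\nu_k\bigl(\nabla v_k+\nabla v_k^T+(\lambda-1)(\dive v_k)I_3\bigr)-\eps_k^{-1}p_kI_3.
\]
The trace is defined since $\dive\mathbb T_k\in L^2$. Let $\varphi$ be a compactly supported smooth solenoidal field which equals a constant vector $e$ near the obstacle. With $\rho_k=r(0,\eps_kp_k)$, the momentum and continuity equations give
\[
\mathcal D_k\cdot e=-\frac d{dt}\int_\Omega\rho_kv_k\cdot\varphi+\int_\Omega\rho_kv_k\cdot\cT_k\varphi+\nu_k\int_\Omega v_k\cdot\Delta\varphi.
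\]
By Theorem~\ref{T2}, the right side converges in the sense of distributions to
\[
-\int_\Omega(\partial_tv+\cT v)\cdot\varphi=-\int_{\partial\Omega}\bigl(\partial_t\Phi+\tfrac12|v-V|^2\bigr)\,\mathbf n\cdot e.
\]
The first term equals $-e\cdot\mathbb M\dot V$ by Green's formula. For the second, the tensor $\frac12|v-V|^2I_3-(v-V)\otimes(v-V)$ is divergence-free and differs from a constant by $O(|x|^{-3})$. Since $(v-V)\cdot\mathbf n=0$ on $\partial\Omega$, the divergence theorem shows that this term vanishes.
\end{proof}

\end{document}
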